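\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\nL}{\mathfrak{n}}
\newcommand{\uL}{\mathfrak{u}}
\newcommand{\bL}{\mathfrak{b}}
\newcommand{\eL}{\mathfrak{e}}
\newcommand{\lL}{\mathfrak{l}}
\newcommand{\mL}{\mathfrak{m}}
\newcommand{\FP}{\operatorname{FP}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{kor}[thrm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}
\numberwithin{equation}{section}
\begin{document}
\title[]{Cusp finiteness for discrete subgroups of rank one Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

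\begin{abstract}
Let $h$ be the volume entropy of a real, complex, quaternionic or octonionic hyperbolic space and let $q=\lceil h/2\rceil$. We prove that a discrete group of isometries of type $\FP_q(\Q)$ has only finitely many cusps of rank at least $q$. For example, a finitely presented discrete subgroup of $\operatorname{PU}(2,1)$ has finitely many cusps of rank at least two. Nothing is assumed about the covolume or the critical exponent, and the cusps need not have precisely invariant horoballs. The proof uses truncated Eisenstein series with twisted coefficients, which become closed in the limit.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
In this article we extend Sullivan's finiteness theorem for cusps from hyperbolic $3$-space to all symmetric spaces of rank one and non-compact type.

We begin with the setting. Let $\X=G/K$ be such a space, with $\dim\X\geq 3$ and maximal sectional curvature $-1$. Let $h$ be its volume entropy and put $q:=\lceil h/2\rceil$. The possibilities are
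\[
\begin{array}{c|cccc}
G&\operatorname{SO}^0(n,1)&\operatorname{SU}(n,1)&\operatorname{Sp}(n,1)&F_4^{(-20)}\\ \hline
h&n-1&2n&4n+2&22\\
q&\lfloor n/2\rfloor&n&2n+1&11
\end{array}
\]
where $n\geq3$ in the first column and $n\geq 2$ in the next two. A \emph{cusp} of a discrete group $\Gamma\subset\Isom(\X)$ is a $\Gamma$-orbit of parabolic fixed points, or equivalently a conjugacy class of maximal parabolic subgroups. These subgroups are virtually nilpotent, and the \emph{rank} of the cusp is their Hirsch length.

Sullivan \cite{Su} proved that a finitely generated discrete group of isometries of $\mathbb{H}^3$ has finitely many cusps. In higher dimensions this is false. Kapovich and Potyagailo \cite{KP}, \cite{Ka1} found a finitely generated free group acting on $\mathbb{H}^4$ with infinitely many cusps of rank one. Italiano, Martelli and Migliorini \cite{IMM} found groups with infinitely many cusps of maximal rank which are finitely generated in dimensions $5$ and $6$ and finitely presented in dimensions $7$ and $8$. The problem of what remains of the three-dimensional finiteness theorems is surveyed in \cite[section 10]{Ka2}; for the complex hyperbolic background see \cite{Ka3}.

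The published positive results that we know of concern cusps of maximal or nearly maximal rank, or groups of small critical exponent. Liu and Wang proved cusp finiteness for finitely generated groups of critical exponent less than one \cite{LW1}. In \cite{LW2}, the work closest to ours, they attach linearly independent Eisenstein classes to the cusps of full rank of a real hyperbolic manifold.

Recall that $\Gamma$ is of type $\FP_q(\Q)$ if the trivial module $\Q$ has a projective $\Q\Gamma$-resolution which is finitely generated in degrees $\leq q$. This holds if $\Gamma$ has a classifying space with finite $q$-skeleton. Our main result reads as follows.

\begin{thrm}\label{Main}
A discrete subgroup of $\Isom(\X)$ of type $\FP_q(\Q)$ has only finitely many cusps of rank at least $q$.
\end{thrm}

For $\mathbb{H}^3$ one has $q=1$, and this is Sullivan's theorem. The spaces with $q=2$ give the next statement.

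\begin{kor}
A finitely presented discrete subgroup of $\operatorname{PU}(2,1)$, $\Isom(\mathbb{H}^4)$ or $\Isom(\mathbb{H}^5)$ has only finitely many conjugacy classes of maximal parabolic subgroups which are not virtually cyclic.
\end{kor}

By \cite{Ka1}, the bound on the rank in Theorem \ref{Main} cannot be lowered for $\mathbb{H}^4$ and $\mathbb{H}^5$. By \cite{IMM}, the condition $\FP_q$ cannot be replaced by $\FP_{q-1}$ for $\mathbb{H}^5$ and $\mathbb{H}^7$. We make no claim of optimality in the other cases.

Theorem \ref{Main} is deduced from an inequality that needs no finiteness assumption. A linear group is \emph{neat} if the eigenvalues of each of its elements generate a torsion-free group. Put $m:=10$ in the octonionic case and $m:=q$ otherwise.

\begin{thrm}\label{Ineq}
There is a finite-dimensional representation $\mathcal{V}$ of $G$ such that, for every neat discrete subgroup $\Gamma$ of $G$, the number of cusps of $\Gamma$ of rank at least $q$ is at most $\dim H^m(\Gamma;\mathcal{V})$.
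\end{thrm}

We now explain the proof. For a lattice, Harder \cite{Ha} lifts a Kostant class of the nilpotent Lie algebra of a cusp to a closed form and sums its translates; see also \cite[sections 5--8]{Pf} for real hyperbolic manifolds with twisted coefficients. The form has norm $y^s$, where $y$ is the height, and from the middle degree on $s$ can be made large by the choice of the coefficients. For a general discrete group the proof of convergence breaks down for every $s$, for two reasons. The cross section of the cusp may have infinite volume. Moreover, there need not be a precisely invariant horoball \cite{Ap}, so that the height can be unbounded on an orbit.

We therefore cut the form off at horizontal distance $T$ from the core of the cusp. If the weights in Kostant's theorem have a gap of length $b$, the cut-off form can be corrected so that its differential gains a factor $(y/T)^{b+1}$. On the other hand, an orbit reaches only the height $O(T^\alpha)$, $\alpha<1$, within this distance. For suitable $b$, the differential of the truncated series thus tends to zero as $T\to\infty$. We never take the limit of the series itself.

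It remains to find coefficients for which the gap is large while the Kostant class stays non-zero on the cusp group. These two requirements compete. For abelian cusps we meet them by explicit invariants. For non-abelian cusps we use a transversality lemma and a slice for a unipotent group on a flag variety.

The sections are arranged as follows. Section \ref{SecPr} fixes the notation and recalls the structure of cusp groups. In section \ref{SecThin} we estimate the height of orbits. In section \ref{SecForms} we construct the cut-off forms, and in section \ref{SecEis} we sum them. The coefficients are chosen in sections \ref{SecAb} and \ref{SecNonab}, and the theorems are proved in section \ref{SecEnd}.

\section{Preliminaries}\label{SecPr}

\subsection{}
Let $G=NAK$ be an Iwasawa decomposition, $o\in\X$ the point fixed by $K$, and $M$ the centralizer of $A$ in $K$. The group $M$ is connected. Let $\infty\in\partial\X$ be the point fixed by $MAN$. We have $\nL=\nL_1\oplus\nL_2$, where a generator $H$ of the Lie algebra of $A$ acts by $i$ on $\nL_i$, and
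\[
h=\dim\nL_1+2\dim\nL_2,\qquad q=\lceil\tfrac12\dim\nL_1\rceil+\dim\nL_2 .
\]
The space $\nL_2$ is central in $\nL$. For every non-zero linear form $\ell$ on $\nL_2$, the form $\ell([\cdot,\cdot])$ on $\nL_1$ is non-degenerate. We give $\nL$ the inner product induced by $T_o\X$.

Let $a_y:=\exp((\log y)H)$. Each $x\in\X$ is uniquely of the form $\nu a_yo$ with $\nu\in N$, and we call $y(x):=y$ its height. The function $\log y$ is $1$-Lipschitz, the volume element is $y^{-h-1}d\nu\,dy$, and balls of radius $r$ have volume $O(e^{hr})$.

\subsection{}
Fix a Cartan subalgebra $\mathfrak{t}$ of $\mathfrak{g}_\C$ containing $H$, and a system of positive roots containing the roots of $\nL_\C$. Let $W_G$ be the Weyl group and $\rho$ the half-sum of the positive roots, so that $\rho(H)=h/2$. Let $\mathcal{B}$ be the variety of Borel subalgebras of $\mathfrak{g}_\C$.

Let $V=V_\lambda$ be the irreducible representation of $G_\C$ of highest weight $\lambda$. Each $\bL\in\mathcal{B}$ has an eigenvector $v_\bL\in V$, unique up to a scalar. Let $L_\lambda$ be the dual of the line bundle $\bL\mapsto\C v_\bL$. The Borel--Weil theorem gives $V^*=H^0(\mathcal{B},L_\lambda)$.

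Let $C^j:=\Lambda^j\nL_\C^*\otimes V$, with the Lie algebra differential $\partial$ and the natural action of $MA$. We say that $\Phi\in C^j$ has \emph{order} $s$ if $a_y\Phi=y^{-s}\Phi$. The map $\partial$ preserves orders. By Kostant's theorem \cite{Ko}, every order which occurs in $H^*(\nL;V)$ belongs to
\begin{equation}\label{Kostant}
\mathcal{S}(\lambda):=\{h/2-w(\lambda+\rho)(H)\colon w\in W_G\}.
\end{equation}

Let $\bL$ be a Borel subalgebra containing $H$. It is $M_\C$-conjugate to the image of the standard Borel subalgebra under some $w\in W_G$. Let $\eta_\bL$ generate the top exterior power of $(\nL_\C/\nL_\C\cap\bL)^*$. Kostant's cocycles are the following.

\begin{lem}\label{LemCoc}
The element $\Phi_\bL:=\eta_\bL\otimes v_\bL$ is a cocycle of order $h/2-w(\lambda+\rho)(H)$.
\end{lem}
\begin{proof}
We may assume $\mathfrak{t}\subset\bL$. Then $\eta_\bL$ is the product of the dual root vectors $X_\beta^*$ for the roots $\beta$ of $\nL_\C$ that are not roots of $\bL$. If such a $\beta$ is a sum of two roots of $\nL_\C$, one of them is again not a root of $\bL$. Hence $\eta_\bL$ is closed. For every root $\beta$ of $\nL_\C$, either $X_\beta v_\bL=0$ or $X_\beta^*\wedge\eta_\bL=0$. Thus $\partial\Phi_\bL=0$. The orders of $\eta_\bL$ and $v_\bL$ are $(\rho-w\rho)(H)$ and $-w\lambda(H)$.
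\end{proof}

\subsection{}
Until section \ref{SecEnd}, $\Gamma$ is a neat discrete subgroup of $G$; in particular it is torsion-free. We call a cusp \emph{large} if its rank is at least $q$. We use two standard facts, for which we refer to \cite{Bo}. If $\infty$ is a parabolic fixed point, its stabilizer $\Gamma_\infty$ is virtually nilpotent and lies in $MN$. Further, by the Margulis lemma there is $\varepsilon_0>0$ such that two parabolic elements of $\Gamma$ which move a common point by less than $\varepsilon_0$ have the same fixed point.

\begin{lem}\label{LemStr}
Let a large cusp be given. After conjugating $\Gamma$, it is represented by $\infty$ and the following holds.
\begin{enumerate}
\item There are a connected subgroup $U\subset N$ and a torus $R\subset M$ centralizing $U$, such that $\Gamma_\infty\subset UR$ projects isomorphically onto a cocompact lattice $\Gamma_U$ of $U$.
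\item One has $\uL=\uL_1\oplus\nL_2$ with $\uL_1\subset\nL_1$ and $\dim\uL_1\geq\frac12\dim\nL_1$.
\item If $\uL$ is abelian and $\nL_2\neq0$, then $G=\operatorname{SU}(n,1)$, the space $\uL_1$ is Lagrangian and $R$ is trivial.
\end{enumerate}
\end{lem}
\begin{proof}
By neatness, the Zariski closure of $\Gamma_\infty$ in $G_\C$ is connected. It is therefore nilpotent, hence the product of a unipotent group and a torus, both defined over $\R$. Let $U$ and $R$ be their groups of real points. Since $M$ is compact, $U\subset N$ and $R$ is compact, so $R\subset M$ after a conjugation by $N$. The projection of $\Gamma_\infty$ to $U$ is injective, with discrete and Zariski dense image. Thus the image is a cocompact lattice and $\dim U$ is the rank \cite[Chapter II]{Ra}.

Suppose that a linear form $\ell\neq0$ on $\nL_2$ vanishes on $\uL\cap\nL_2$. Then the projection of $\uL$ to $\nL_1$ is isotropic for $\ell([\cdot,\cdot])$, which forces $\dim\uL<q$. This proves (2).

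An abelian subspace of $\nL_1$ has dimension at most $n-1$ for $\operatorname{Sp}(n,1)$ and at most $1$ for $F_4^{(-20)}$. Both bounds are less than $\frac12\dim\nL_1$. For $\operatorname{SU}(n,1)$, an abelian $\uL_1$ is Lagrangian and so spans $\nL_1$ over $\C$. Then $R$ centralizes $N$ and is trivial.
\end{proof}

In this situation we say that the cusp is in \emph{standard position}. Let $\eL$ be the orthogonal complement of $\uL_1$ in $\nL_1$ and let $k:=\dim\eL$. We identify $N/U$ with $\eL$. For $x=\nu a_yo$, let $t(x)$ be the norm of the image of $\nu$ in $\eL$. The functions $t$ and $y$ are $\Gamma_\infty$-invariant. Finally we put
\[
\alpha:=\begin{cases}1/2&\text{if }G=\operatorname{SO}^0(n,1),\\
(n-1)/2n&\text{if }G=\operatorname{SU}(n,1)\text{ and $\uL$ is abelian},\\
0&\text{if $\uL$ is not abelian.}\end{cases}
\]

\section{The height of orbits near a cusp}\label{SecThin}
We fix a large cusp in standard position. The first lemma is a substitute for an invariant horoball. For screw translations of $\mathbb{H}^4$, estimates of this kind are due to Erlandsson and Zakeri \cite{EZ}.

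\begin{lem}\label{LemThin}
For every $\varepsilon>0$ there is $C>0$ such that each $x\in\X$ with $y(x)\geq C(1+t(x))^\alpha$ is moved by less than $\varepsilon$ by a non-trivial element of $\Gamma_\infty$.
\end{lem}
\begin{proof}
Let $x=\nu a_yo$, $t=t(x)$ and $\gamma=ur\in\Gamma_\infty$. Write $\nu^{-1}ur\nu r^{-1}=\exp(Y_1+Y_2)$ with $Y_i\in\nL_i$. Then
\[
d(x,\gamma x)=d\bigl(o,\exp(y^{-1}Y_1+y^{-2}Y_2)o\bigr).
\]
So it suffices to find $\gamma\neq1$ with $|Y_i|=O((1+t)^{i\alpha})$. If $\uL$ is not abelian, take a fixed non-trivial commutator. It lies in $\exp\nL_2$.

In the real case $Y_2=0$ and $|Y_1|\leq|\log u|+t\|\Ad r-1\|$. Moreover $\dim R\leq k\leq\dim U$. For an integer $Q\geq1$, divide $R$ into $Q^{\dim R}$ cubes. Among the $(Q+1)^{\dim U}$ elements of $\Gamma_\infty$ whose coordinates in a fixed basis lie in $[0,Q]$, two have their $R$-components in the same cube. Their quotient satisfies $|Y_1|=O(Q+t/Q)$. Take $Q=\lceil(1+t)^{1/2}\rceil$.

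In the abelian complex case, $\log\Gamma_\infty$ is a lattice in $\uL_1\oplus\nL_2\cong\R^{n-1}\oplus\R$. By Minkowski's theorem it contains $X_1+X_2\neq0$ with $|X_1|\leq Q^{-1}$ and $|X_2|=O(Q^{n-1})$. Since $\uL_1$ is isotropic, $Y_1=X_1$ and $|Y_2|=O(Q^{n-1}+t/Q)$. Take $Q=(1+t)^{1/n}$.
\end{proof}

Let $\xi$ represent a large cusp, possibly the same one. Choose $g\in G$ with $g\infty=\xi$ such that this cusp is in standard position for $g^{-1}\Gamma g$, with unipotent group $U'$. We put $S_{\xi}(y'):=gU'a_{y'}o$. This set is compact modulo $\Gamma_\xi$.

\begin{lem}\label{LemSum}
Let $\sigma>h$ and let $\mathcal{K}\subset\X$ be compact. There is $C>0$ such that the following holds for all $T\geq1$.
\begin{enumerate}
\item If $x\in\mathcal{K}$, then $y(\gamma x)\leq CT^\alpha$ for all $\gamma\in\Gamma$ with $t(\gamma x)\leq T$, and
\[
\sum_{\gamma\in\Gamma_\infty\backslash\Gamma,\ t(\gamma x)\leq T}y(\gamma x)^\sigma\leq C\,T^{k+\alpha(\sigma-h)}.
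\]
\item If $x\in S_\xi(y')$ with $y'\geq1$, the same is true for those $\gamma$ with $\gamma\xi\neq\infty$, provided that the bound for the sum is multiplied by $(y')^{2h}$.
\end{enumerate}
\end{lem}
\begin{proof}
The displacement of points of $\Gamma\mathcal{K}$ by non-trivial elements of $\Gamma$ is bounded below. So the bound on the height in (1) follows from Lemma \ref{LemThin}. This also gives the bound in (2) for bounded $y'$. If $y'$ is large, then $x$ is moved by less than $\varepsilon_0$ by a non-trivial element of $\Gamma_\xi$. If also $y(\gamma x)>CT^\alpha$ with $C$ large, then $x$ is moved by less than $\varepsilon_0$ by a non-trivial element of $\gamma^{-1}\Gamma_\infty\gamma$. Hence $\gamma\xi=\infty$.

For the $\gamma$ under consideration, the unit ball around $\gamma x$ therefore lies in the set $D:=\{t\leq C'T,\ y\leq C'T^\alpha\}$, and $y$ is comparable to $y(\gamma x)$ on this ball. No point lies in more than $\mu(x):=\#\{\gamma\in\Gamma\colon d(x,\gamma x)\leq2\}$ of the unit balls around the points of $\Gamma x$. Thus the sum is bounded by a constant times
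\[
\mu(x)\int_{\Gamma_\infty\backslash D}y^{\sigma-h-1}d\nu\,dy=O\bigl(\mu(x)\,T^{k+\alpha(\sigma-h)}\bigr).
\]
If $d(x,\gamma x)\leq2$ then $d(o,\gamma o)\leq2+2d(o,x)$, so that $\mu(x)=O(e^{2hd(o,x)})$. In (2) we may translate $x$ by $\Gamma_\xi$ to achieve $d(o,x)\leq\log y'+O(1)$.
\end{proof}

\section{Almost closed forms on the cusp}\label{SecForms}
We keep a large cusp in standard position. Give $V=V_\lambda$ a $K$-invariant inner product for which $A$ is self-adjoint. The formula $|v|_{go}:=|g^{-1}v|$ defines a $G$-invariant metric on the flat bundle $\X\times V$. For a $V$-valued form $\theta$ we write $g^*\theta$ for the pullback composed with $g^{-1}$, so that $|g^*\theta|(x)=|\theta|(gx)$.

A smooth function $f\colon N\to C^j$ defines a $V$-valued form on $N$, whose value at $\nu$ on left-invariant vector fields is $\nu\cdot f(\nu)(X_1,\dots,X_j)$. Let $\omega_f$ be its pullback under $\nu a_yo\mapsto\nu$. In the isometric trivialization given by the action of $NA$, the form $\omega_f$ is the function $a_y^{-1}f(\nu)$. In particular
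\begin{equation}\label{Norm}
|\omega_f|(\nu a_yo)=y^s|f(\nu)|\quad\text{if $f$ has order $s$.}
\end{equation}
Suppose that $f$ is a function on $\eL=N/U$. Then $d\omega_f=\omega_{\partial f+d_\eL f}$, where $d_\eL f=\sum X_i^*\wedge X_if$ for a basis $X_i$ of $\eL$. The operator $d_\eL$ raises the order by one, has square zero and anticommutes with $\partial$. If $f$ is $R$-equivariant, then $\omega_f$ is $\Gamma_\infty$-invariant.

The correction in the next lemma is the one that produces the splitting operators of the Bernstein--Gelfand--Gelfand complex \cite{CSS}.

\begin{lem}\label{LemCut}
Let $\Phi\in C^m$ be an $R$-invariant cocycle of order $s$, and let $b\in\mathbb{N}$ be such that $\mathcal{S}(\lambda)\cap(s,s+b]=\emptyset$. Then there are $\Gamma_\infty$-invariant $m$-forms $\omega_T$, $T\geq1$, which are supported in $\{t\leq T\}$, equal $\omega_\Phi$ near $\{t=0\}$, and satisfy
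\[
|\omega_T|=O(y^s),\qquad |d\omega_T|=O(T^{-b-1}y^{s+b+1})
\]
uniformly on every region $y\leq CT$. The same bounds hold for all covariant derivatives with respect to the canonical $G$-invariant metric connection.
\end{lem}
\begin{proof}
Choose an $MA$-equivariant linear map $\kappa\colon C^{m+1}\to C^m$ such that $\partial\kappa$ is the identity on $\partial C^m$. Let $\chi$ be a smooth radial function on $\eL$, supported in the unit ball and equal to $1$ near $0$. Put
\[
f_0:=\chi\Phi,\qquad f_{i+1}:=-\kappa\,d_\eL f_i\quad(0\leq i<b).
\]
Then $f_i$ is $R$-equivariant of order $s+i$, and it vanishes near $0$ if $i\geq1$.

We claim that $\partial f_{i+1}=-d_\eL f_i$ for $i<b$. By induction, with $f_{-1}=0$, we have $\partial d_\eL f_i=-d_\eL\partial f_i=d_\eL d_\eL f_{i-1}=0$. So the values of $d_\eL f_i$ are cocycles of order $s+i+1$. By \eqref{Kostant} they are coboundaries, which proves the claim.

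Now let $\omega_T$ be the form attached to $X\mapsto\sum_{i=0}^bT^{-i}f_i(X/T)$. Its differential is attached to $T^{-b-1}(d_\eL f_b)(X/T)$, and \eqref{Norm} gives the bounds. In the trivialization by $NA$ the connection has constant coefficients, and the left-invariant vector fields are $y\partial_y$ and $y^iX$ for $X\in\nL_i$. So each derivative costs a factor $O(1+y/T)$.
\end{proof}

Next we define periods. An element $\zeta\in\Lambda^m\uL_\C\otimes V^*$ is a \emph{cycle} if it annihilates the coboundaries of $\uL$ with values in $V$. Let $\zeta$ be an $R$-invariant cycle which annihilates all cochains of order different from $s$. The restriction of a $\Gamma_\infty$-invariant $V$-valued $m$-form $\theta$ to $S_\infty(y)=Ua_yo$ is attached, as above, to a function $f\colon U\to\Lambda^m\uL_\C^*\otimes V$. The function $\langle f,\zeta\rangle$ is $\Gamma_U$-invariant. Let $I_y(\theta)$ be its mean over $\Gamma_U\backslash U$.

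\begin{lem}\label{LemPer}
One has $I_y(\omega_\Phi)=\langle\Phi,\zeta\rangle$ for $R$-invariant $\Phi\in C^m$, and
\[
|I_y(\theta)|\leq Cy^{-s}\sup_{S_\infty(y)}|\theta|,\qquad
|y\partial_yI_y(\theta)|\leq Cy^{-s}\sup_{S_\infty(y)}|d\theta|.
\]
Moreover, $I_y$ vanishes on the differentials of $\Gamma_\infty$-invariant forms.
\end{lem}
\begin{proof}
The formula for $I_y(\omega_\Phi)$ is clear. The first estimate follows from $|a_y^{-1}f|\leq|\theta|$ and $\langle f,\zeta\rangle=y^{-s}\langle a_y^{-1}f,\zeta\rangle$.

A differential is attached to a function $\partial f'+\sum X_i^*\wedge X_if'$, where now $X_i$ is a basis of $\uL$. The first term is annihilated by $\zeta$. Since $R$ centralizes $\uL$, the functions $\langle X_i^*\wedge f',\zeta\rangle$ are $\Gamma_U$-invariant, so their derivatives have mean zero. This proves the last statement. By Cartan's formula, $y\partial_yI_y(\theta)$ is then the value of $I_y$ on the contraction of $d\theta$ with the unit vector field $y\partial_y$. This gives the second estimate.
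\end{proof}

\section{Truncated Eisenstein series}\label{SecEis}

\begin{defn}\label{Det}
The representation $V=V_\lambda$ \emph{detects} a large cusp if, in standard position, there are a cocycle $\Phi\in C^m$ of order $s$, an $R$-invariant cycle $\zeta\in\Lambda^m\uL_\C\otimes V^*$ and $b\in\mathbb{N}$ such that
\begin{enumerate}
\item $\langle\Phi,\zeta\rangle\neq0$;
\item $\mathcal{S}(\lambda)\cap(s,s+b]=\emptyset$;
\item $s>2h$ and $\delta:=b+1-k-\alpha(s+b+1-h)>0$.
\end{enumerate}
\end{defn}

Averaging over $R$, we may assume that $\Phi$ is $R$-invariant. Since $\uL$ is $A$-stable, we may replace $\zeta$ by its component dual to the order $s$. We normalize $\langle\Phi,\zeta\rangle=1$.

\begin{prop}\label{PropInd}
The number of large cusps of $\Gamma$ detected by $V$ is at most $\dim H^m(\Gamma;V)$.
\end{prop}
\begin{proof}
We compute $H^m(\Gamma;V)$ by $\Gamma$-invariant forms on $\X$. Let $\xi_1,\dots,\xi_r$ represent distinct cusps detected by $V$, with orders $s_i$ and periods $I^i_y$ along $S_{\xi_i}(y)$. By Lemma \ref{LemPer}, the $I^i_1$ define linear forms on $H^m(\Gamma;V)$. Suppose that $J:=\sum c_iI_1^i$ vanishes on all closed forms. By symmetry it suffices to show that $c_1=0$.

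Put $\xi_1=\infty$ in standard position, take $\omega_T$ from Lemma \ref{LemCut}, and define
\[
\Theta_T:=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\gamma^*\omega_T .
\]
By Lemma \ref{LemCut} and Lemma \ref{LemSum}(1) with $\sigma=s_1$, the series converges locally uniformly with all derivatives. So $\Theta_T$ is a smooth $\Gamma$-invariant form. The same lemmas with $\sigma=s_1+b+1$ show that $d\Theta_T$ and all its derivatives are $O(T^{-\delta})$ on compact sets.

By de Rham's theorem, $d$ has closed range in the Fr\'echet space of smooth invariant forms. By the open mapping theorem, $J(\theta)$ is thus a continuous function of $d\theta$. Therefore
\begin{equation}\label{Jzero}
\lim_{T\to\infty}J(\Theta_T)=0 .
\end{equation}

We now compute the periods of $\Theta_T$. The equation $\gamma\xi_i=\infty$ holds only for $i=1$ and the trivial coset. Near $S_{\xi_1}(y)$ the corresponding term is the closed form $\omega_\Phi$. To all other terms we apply Lemma \ref{LemSum}(2). Together with Lemma \ref{LemPer} this gives, for $y\geq1$,
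\[
|I^i_y(\Theta_T)-\delta_{i1}|\leq C(T)\,y^{2h-s_i},\qquad
|y\partial_yI^i_y(\Theta_T)|\leq C\,T^{-\delta}y^{2h-s_i},
\]
where the second constant is independent of $T$. Since $s_i>2h$, the first inequality shows that $I^i_y(\Theta_T)\to\delta_{i1}$ as $y\to\infty$ for fixed $T$. Integrating the second one against $dy/y$ over $[1,\infty)$, we get $I^i_1(\Theta_T)=\delta_{i1}+O(T^{-\delta})$. Hence $J(\Theta_T)\to c_1$, and $c_1=0$ by \eqref{Jzero}.
\end{proof}

We shall mostly use cycles of the following kind. Let $\uL'\subset\uL_\C$ be a subalgebra with basis $X_1,\dots,X_m$, and let $\psi\in V^*$ be invariant under $\uL'$ and $R$. Since $\uL'$ is nilpotent,
\begin{equation}\label{Cycle}
\zeta:=X_1\wedge\dots\wedge X_m\otimes\psi
\end{equation}
is an $R$-invariant cycle. It pairs non-trivially with $\Phi_\bL$ if $\uL'$ is a complement to $\nL_\C\cap\bL$ in $\nL_\C$ and $\psi(v_\bL)\neq0$.

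\section{The coefficients for abelian cusps}\label{SecAb}
For $\operatorname{SO}^0(n,1)$ and $\operatorname{SU}(n,1)$ we write $\C^{n+1}=\C e_+\oplus E\oplus\C e_-$, where $H$ acts on the summands by $1$, $0$ and $-1$.

In the real case $\alpha=1/2$, so condition (3) forces the gap to grow with the order. We achieve this with powers of a normal volume element, which also serve as coefficients of the totally geodesic cycles in \cite{FM}.

\begin{prop}\label{PropReal}
Let $G=\operatorname{SO}^0(n,1)$. There is a representation, depending only on $n$, which detects every large cusp.
\end{prop}
\begin{proof}
We identify $\nL_\C$ with $E$, so that $Xe_-=X$ and $XY=-(X,Y)e_+$ for $X,Y\in E$. Let $l:=\lfloor(n-1)/2\rfloor=n-1-m$, $a:=2h$ and $b:=3h$. Fix an $M_\C$-orbit of isotropic $l$-planes $I\subset E$, and let $v_I$ generate $\Lambda^lI$. Let $\bL$ be the stabilizer of a full isotropic flag ending in $I\subset I+\C e_-$. It contains $H$, satisfies $\nL_\C\cap\bL=I$, and has the eigenvector
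\[
v_\bL=(e_-\wedge v_I)^{\otimes a}\otimes v_I^{\otimes b}.
\]
Let $V$ be the representation generated by $v_\bL$. Its highest weight is $(a+b,\dots,a+b,\pm a)$, with $l+1$ entries. The cocycle $\Phi_\bL$ has degree $m$ and order $s=a+m$.

The elements of $\mathcal{S}(\lambda)$ are the numbers $h/2\pm(\lambda+\rho)_i$, where $\rho_i=(n+1)/2-i$. Those larger than $s$ are at least $s+b+1$. Since $2k\leq h$ and $2h<s\leq b$, conditions (2) and (3) of Definition \ref{Det} hold.

Choose orthonormal vectors $X_1,\dots,X_m\in\uL$ and complete them by $Y_1,\dots,Y_l$ to an orthonormal basis of $\nL$. The form $\beta:=(Y_1,\cdot)\wedge\dots\wedge(Y_l,\cdot)$ on $\C^{n+1}$ and the coordinate $e_-^*$ are invariant under the $X_i$ and under $R$. Hence so is $\psi:=(e_-^*\wedge\beta)^{\otimes a}\otimes\beta^{\otimes b}$. Let $I$ be the span of the vectors $X_j+iY_j$, $j\leq l$. After changing the sign of $Y_1$ if necessary, $I$ lies in the fixed orbit. It is a complement to the span of the $X_j$, and $\beta(v_I)\neq0$. So the cycle \eqref{Cycle} satisfies condition (1).
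\end{proof}

In the complex case our invariants make the order as large as the gap. Here it matters that $\alpha$ is strictly less than $1/2$.

\begin{prop}\label{PropLag}
Let $G=\operatorname{SU}(n,1)$. There is a representation, depending only on $n$, which detects every large cusp with abelian $\uL$.
\end{prop}
\begin{proof}
We have $\nL_\C=\Hom(\C e_-,E\oplus\C e_+)\oplus\Hom(E,\C e_+)$. Since $\uL_1$ is Lagrangian, $\uL_\C$ projects isomorphically onto the first summand. Let $Z\in\nL_{2,\C}$ be given by $Ze_-=e_+$. Then $\mathcal{A}:=\C\cdot1+\uL_\C$ is a commutative matrix algebra with $\uL_\C^2\subset\C Z$ and $\uL_\C^3=0$. We identify $\mathcal{A}$ with $\C^{n+1}$ by $g\mapsto ge_-$. The group $U_\C=1+\uL_\C$ then acts by multiplication. For $g,f\in\mathcal{A}$ put
\[
\varphi(g,f):=e_-^*(g)^3\,e_+^*(g^{-1}f).
\]
Since $\uL_\C^3=0$, this is a polynomial, quadratic in $g$ and linear in $f$. It is $U_\C$-invariant, and $\varphi(g,g)=0$ and $\varphi(e_-,e_+)=1$. Thus $\varphi$ depends, up to the appropriate scaling, only on the flag $\C g\subset\C g+\C f$, and it is a section of $L_{(2,1,0,\dots,0)}$.

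Let $b:=n^2$ and $\psi:=e_-^*(g)^n\varphi^b$. This is a $U_\C$-invariant element of $V_\lambda^*$, where $\lambda=(2b+n,b,0,\dots,0)$. Let $\bL$ be the stabilizer of a full flag beginning with $\C e_-\subset\C e_-+\C e_+$. It contains $H$, and $\nL_\C\cap\bL=\Hom(E,\C e_+)$ is a complement to $\uL_\C$. Moreover $\psi(v_\bL)\neq0$. As $R$ is trivial, \eqref{Cycle} gives condition (1).

The order of $\Phi_\bL$ is $s=(n+1)+(b+n)$. The elements of $\mathcal{S}(\lambda)$ are the numbers $n+(\lambda+\rho)_i-(\lambda+\rho)_j$ with $i\neq j$. They are at least $s+b+1$ if $i=1$ and $j\geq3$, and at most $s$ otherwise. Finally $s>4n$, and with $k=n-1$ we find $\delta=(b+1)/n-(n-1)>0$.
\end{proof}

\section{The coefficients for non-abelian cusps}\label{SecNonab}
Now let $\nL_2\neq0$ and put $l:=\frac12\dim\nL_1$. Since $\alpha=0$, a fixed gap suffices and the order may be arbitrarily large. This freedom lets us construct cycles on an open subset of $\mathcal{B}$ and then clear denominators. Slices over a lowest weight locus are used in a similar way in the invariant theory of graded unipotent groups \cite{BDHK}.

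In each case we specify below a fundamental weight $\varpi$ by its closed orbit $\mathcal{Y}\subset\mathbb{P}(V_\varpi)$. Let $V^-$ be the lowest eigenspace of $H$ in $V_\varpi$. The projection $V_\varpi\to V^-$ is $N_\C$-invariant. The set $\mathcal{F}:=\mathcal{Y}\cap\mathbb{P}(V^-)$ is a single $M_\C$-orbit. By the Bruhat decomposition, the points of $\mathcal{Y}$ with non-zero projection form the open set $N_\C\mathcal{F}$. For $z\in\mathcal{F}$, let $\lL_z$ be its stabilizer in $\nL_{1,\C}$.

\begin{enumerate}
\item[(C)] For $\operatorname{SU}(n,1)$ let $p:=\lfloor(n-1)/2\rfloor$ and let $\mathcal{Y}$ be the Grassmannian of $(p+1)$-planes in $\C^{n+1}$. The points of $\mathcal{F}$ are $z=I+\C e_-$, where $I\subset E$ is a $p$-plane. We have $\nL_{1,\C}=E\oplus E^*$ and $\lL_z=I\oplus\operatorname{Ann}I$.
\item[(H)] For $\operatorname{Sp}(n,1)$ let $\mathcal{Y}$ be the Lagrangian Grassmannian of $\C^{2n+2}$. A point $z\in\mathcal{F}$ is the sum of the $(-1)$-eigenspace of $H$ and a Lagrangian $I\subset\C^{2n-2}$. We have $\nL_{1,\C}=\C^2\otimes\C^{2n-2}$ and $\lL_z=\C^2\otimes I$.
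\item[(O)] For $F_4^{(-20)}$ let $\mathcal{Y}$ be the orbit of a long root line in the adjoint representation. In standard coordinates, $\nL_{1,\C}$ has the roots $\frac12(1,\pm1,\pm1,\pm1)$ and is the spin representation of $M=\operatorname{Spin}(7)$. The space $\nL_{2,\C}$ has the roots $e_1$ and $e_1\pm e_j$. The variety $\mathcal{F}$ is the quadric in $\mathbb{P}(V^-)\cong\mathbb{P}(\nL_{2,\C})$. If $z$ is the root line of $-e_1-e_2$, then $\lL_z$ has the roots $\frac12(1,-1,\pm1,\pm1)$, and the stabilizer of $z$ in $\nL_{2,\C}$ is the root line of $e_1-e_2$.
\end{enumerate}

In all cases $\lL_z$ is an $l$-dimensional isotropic subspace for the complexified inner product. In cases (C) and (H) it is the whole stabilizer of $z$ in $\nL_\C$. In case (O) the stabilizer is $\lL_z\oplus\C Z_z$, where $Z_z\in\nL_{2,\C}$ corresponds to $z$ under the isomorphism of $M$-modules $V^-\cong\nL_{2,\C}$. So the stabilizer always has codimension $m$. One also reads off from the list that the line bundle $\Lambda^l(\nL_{1,\C}/\lL_z)$ on $\mathcal{F}$ is the restriction of $L_{2\varpi}$. The isomorphism is equivariant up to a character of $M_\C$.

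\begin{lem}\label{LemTrans}
Let $W\subset\nL_{1,\C}$ be the complexification of an $l$-dimensional real subspace of $\nL_1$. Then $W\cap\lL_z=0$ for some $z\in\mathcal{F}$.
\end{lem}
\begin{proof}
Suppose not. Let $z$ lie in the dense open set on which $\dim(W\cap\lL_z)$ is minimal. The space $W^\perp\cap\lL_z=(W+\lL_z)^\perp$ has the same dimension. Choose non-zero $v\in W\cap\lL_z$ and $v'\in W^\perp\cap\lL_z$. They are linearly independent, because $W\cap W^\perp=0$.

For $X\in\mL_\C$, the map $\lL_z\to\nL_{1,\C}/W$ induced by $\exp(\epsilon X)$ has maximal rank at $\epsilon=0$. So its derivative sends the kernel into the image, that is, $Xv\in W+\lL_z$. Hence
\begin{equation}\label{Moment}
(Xv,v')=0\quad\text{for all }X\in\mL_\C .
\end{equation}

In case (O), $M_\C$ is transitive on the non-zero isotropic spinors. Thus $\mL_\C v=v^\perp$, and \eqref{Moment} gives $v'\in\C v$, a contradiction.

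In case (C), write $v=(v_1,v_2)\in E\oplus E^*$, and likewise $v'$. Then \eqref{Moment} reads $v_1\otimes v_2'=v_1'\otimes v_2$. By independence, $v$ lies in $W\cap E$ or in $W\cap E^*$. These two spaces are complex conjugate, so they have dimension at most $p$. For generic $I$ they meet neither $I$ nor $\operatorname{Ann}I$, a contradiction.

In case (H), write $v=(v_1,v_2)$ with $v_i\in\C^{2n-2}$. Then \eqref{Moment} gives $v_1v_2'=v_2v_1'$ in the symmetric algebra. By independence and unique factorization, $v$ is a decomposable tensor. For $[e]\in\mathbb{P}^1$ let $W_e:=\{f\colon e\otimes f\in W\}$. We have shown that a generic Lagrangian meets the closed cone $\bigcup_eW_e$ non-trivially. By Kleiman's transversality theorem \cite{Kl}, this cone has dimension at least $n$.

On the other hand, complex conjugation preserves $W$ and has no fixed point on $\mathbb{P}^1$. So $\dim W_e\leq l/2=n-1$, and equality must hold for generic $e$. For generic $e,e'$ we obtain $W=e\otimes W_e\oplus e'\otimes W_{e'}$, which implies $W_{e+e'}\subset W_e\cap W_{e'}$. Thus $W_e$ does not depend on $e$, and the cone has dimension $n-1$. This is again a contradiction.
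\end{proof}

\begin{prop}\label{PropNonab}
There is a representation, depending only on $G$, which detects every large cusp with non-abelian $\uL$.
\end{prop}
\begin{proof}
Fix $z_0\in\mathcal{F}$. Let $\bL_0$ be a Borel subalgebra of the stabilizer of $z_0$ in $\mathfrak{g}_\C$ which contains $H$ and the stabilizer of $z_0$ in $\nL_\C$. Let $\mathcal{O}:=M_\C\bL_0\subset\mathcal{B}$. This is an irreducible variety which maps onto $\mathcal{F}$, and $\Phi_\bL$ has degree $m$ for $\bL\in\mathcal{O}$. Let $M':=[M,M]$ and fix an integer $b\geq h$ divisible by the order of the centre of $M'$.

\emph{Step 1: an initial section.} The $M_\C$-module generated by $v_{\bL_0}$ in $V_{b\rho}$ is an irreducible direct summand, on which the centre of $M'$ acts trivially. So it has the weight zero for $M'$. Given a cusp, choose a maximal torus of $M$ containing $R$. Let $\psi_0\in V_{b\rho}^*$ be a non-zero vector in the dual summand which is fixed by the intersection of this torus with $M'$. Then $\psi_0$ does not vanish identically on $\mathcal{O}$. The torus $R$ acts on $\psi_0$ through a character of $M$. This character is determined by the action of the centre of $M$ on the summand, so it does not depend on the cusp.

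\emph{Step 2: a slice.} For $\tau=(X_1,\dots,X_l)\in\mathcal{T}:=\nL_{1,\C}^l$, let $\uL_\tau$ be the subalgebra spanned by the $X_i$ and $\nL_{2,\C}$, and let $U_\tau:=\exp\uL_\tau$. The image of $X_1\wedge\dots\wedge X_l$ in $\Lambda^l(\nL_{1,\C}/\lL_z)$ is a section of $L_{2\varpi}$ on $\mathcal{F}$. It is given by a quadratic form on $V^-$. Composing with the projection to $V^-$, we obtain an $N_\C$-invariant section $\Delta_\tau$ on $\mathcal{Y}$, and hence on $\mathcal{B}$, which depends polynomially on $\tau$. In case (O) we fix a linear form $\ell\neq0$ on $\nL_{2,\C}\cong V^-$ and multiply $\Delta_\tau$ by $\ell$.

Let $\Omega\subset\mathcal{T}\times\mathcal{B}$ be the set where $\Delta_\tau\neq0$. For $(\tau,\bL)\in\Omega$, the image of $\bL$ in $\mathcal{Y}$ lies in $N_\C z$ for a unique $z\in\mathcal{F}$, and the $X_i$ span a complement to $\lL_z$. So this image equals $gz$ for a unique
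\[
g=g(\tau,\bL)=\exp\Bigl(\sum c_iX_i+Z\Bigr),
\]
where $Z\in\nL_{2,\C}$ in cases (C), (H) and $Z\in\ker\ell$ in case (O). A bijective morphism of smooth complex varieties is an isomorphism, so $z$ and $g$ are regular on $\Omega$.

A section of a line bundle on $\Omega$ extends to $\mathcal{T}\times\mathcal{B}$ after multiplication by a power of $\Delta_\tau$. The sections below depend linearly on $\psi_0$. Hence one power $j$ works for all $\tau$ and all $\psi_0$, and so does every larger power.

For the given cusp we take for $\tau$ a tuple of linearly independent vectors of $\uL_1$. Then $\uL_\tau\subset\uL_\C$. By Lemma \ref{LemTrans}, $\Delta_\tau$ does not vanish identically on $\mathcal{O}$. The torus $R$ fixes $\tau$, so it acts on $\Delta_\tau$ through a character of $M$ that does not depend on the cusp.

\emph{Step 3: the cycle in cases (C) and (H).} Here $g(\tau,u\bL)=ug(\tau,\bL)$ for $u\in U_\tau$ and $g(\tau,r\bL)=g(\tau,\bL)$ for $r\in R$. Therefore
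\[
\psi:=\Delta_\tau^j\cdot\bigl(v_\bL\mapsto\psi_0(g(\tau,\bL)^{-1}v_\bL)\bigr)
\]
is a $U_\tau$-invariant section of $L_{2j\varpi+b\rho}$. On $\mathcal{O}$ it equals $\Delta_\tau^j\psi_0$. The torus $R$ acts on $\psi$ through a character of $M$ that does not depend on the cusp. In case (H) this character is trivial, since $M$ is semisimple.

In case (C) it is a power of the character $\epsilon$ by which $M$ acts on $e_\pm$, and we remove it as follows. The torus $R$ acts by $\epsilon$ on the complex span of $\uL_1e_-$ in $E$, which has codimension at most $p$. Choose an $R$-eigenbasis $e_1,\dots,e_{n-1}$ of $E$ such that $e_i$ lies in this span for $i>p$. The Pl\"ucker coordinates dual to
\[
e_-\wedge e_{p+1}\wedge\dots\wedge e_{2p}\qquad\text{and}\qquad e_-\wedge e_1\wedge\dots\wedge e_p
\]
are $N_\C$-invariant sections of $L_\varpi$ which do not vanish identically on $\mathcal{O}$. As $R$ has determinant one, their characters are $\epsilon^{-(p+1)}$ and $\epsilon^{n-p}$. We replace $\psi$ by $\psi^{(p+1)(n-p)}$, changing $b$ accordingly, and multiply by powers of the two coordinates to make it $R$-invariant. The exponents can be chosen arbitrarily large and independently of the cusp.

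Since $\mathcal{O}$ is irreducible, there is $\bL\in\mathcal{O}$ at which none of the factors vanishes. The cycle \eqref{Cycle} for $\uL'=\uL_\tau$ pairs non-trivially with $\Phi_\bL$.

\emph{Step 4: the cycle in case (O).} Now $R$ is trivial, because it is connected and centralizes $\nL_2$. On $\Omega$ we normalize $\ell(Z_z)=1$. For $u\in U_\tau$, the equation
\[
u\,g(\tau,\bL)=g(\tau,u\bL)\exp(\vartheta(u,\bL)Z_z)
\]
defines a regular function $\vartheta$, and $\vartheta(uu',\bL)=\vartheta(u,u'\bL)+\vartheta(u',\bL)$. Define sections of $L_{b\rho}$ by
\[
c_u(v_\bL):=\int_0^{\vartheta(u,\bL)}\psi_0\bigl(\exp(xZ_z)\,g(\tau,\bL)^{-1}v_\bL\bigr)\,dx .
\]
The integrand is a polynomial in $x$. From $g(\tau,u\bL)^{-1}u=\exp(\vartheta(u,\bL)Z_z)g(\tau,\bL)^{-1}$ we get $c_{uu'}(v_\bL)=c_u(u'v_\bL)+c_{u'}(v_\bL)$. So the derivative $\dot c$ of $c$ at $u=1$ is a $1$-cocycle of $\uL_\tau$, and its values are regular on $\Omega$. If $\bL\in\mathcal{O}$ lies over $z$, then $\dot c(Z_z)(v_\bL)=\psi_0(v_\bL)$.

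The product $\Delta_\tau^j\dot c$ is a $1$-cocycle with values in $V_{3j\varpi+b\rho}^*$. Since $\uL_\tau$ is nilpotent of dimension $11$, contraction with a generator of $\Lambda^{11}\uL_\tau$ turns it into a $10$-cycle $\zeta$. Choose $\bL\in\mathcal{O}$ at which $\Delta_\tau\psi_0$ does not vanish. The restriction of $\eta_\bL$ to $\uL_\tau$ is a non-zero $10$-form with kernel $\C Z_z$. Hence $\langle\Phi_\bL,\zeta\rangle$ is a non-zero multiple of the value of $\Delta_\tau^j\dot c(Z_z)$ at $\bL$, and so it is not zero.

\emph{Step 5: the gap.} In all cases we have proved condition (1) of Definition \ref{Det} for $\lambda=a\varpi+b\rho$. Here $b\geq h$ is fixed, and $a$ runs through an unbounded set which does not depend on the cusp. Let $w\in W_G$ belong to $\bL_0$ as in Lemma \ref{LemCoc}. Then $w\varpi(H)<0$ is the lowest eigenvalue of $H$ on $V_\varpi$. So the order $s$ of $\Phi_\bL$ tends to infinity with $a$. The element of $\mathcal{S}(\lambda)$ given by $w'\in W_G$ is
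\[
s+a\,(w\varpi-w'\varpi)(H)+(b+1)(w\rho-w'\rho)(H).
\]
The number $(w\varpi-w'\varpi)(H)$ is not positive, and $(w\rho-w'\rho)(H)$ is an integer. For large $a$, this element is therefore either less than $s$ or differs from $s$ by a multiple of $b+1$. This gives condition (2). Finally $\delta=b+1-k>0$, so condition (3) holds for large $a$.
\end{proof}

\section{Proof of the main results}\label{SecEnd}
Let $\mathcal{V}$ be the direct sum of those representations from Propositions \ref{PropReal}, \ref{PropLag} and \ref{PropNonab} which apply to $G$. By Lemma \ref{LemStr}, every large cusp of a neat discrete subgroup of $G$ is detected by one of the summands. Thus Theorem \ref{Ineq} follows from Proposition \ref{PropInd}.

Now let $\Gamma\subset\Isom(\X)$ be discrete and of type $\FP_q(\Q)$. Since $q\geq1$, it is finitely generated. The homomorphism $G\to\Isom(\X)$ has finite kernel, and its image has finite index. So the preimage of $\Gamma$ in $G$ is a finitely generated linear group. It therefore has a neat subgroup $\Gamma'$ of finite index \cite[Theorem 6.11]{Ra}.

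The group $\Gamma'$ maps isomorphically onto a subgroup of finite index of $\Gamma$, so it is of type $\FP_q(\Q)$. As $m\leq q$, the space $H^m(\Gamma';\mathcal{V})$ is finite-dimensional. By Theorem \ref{Ineq}, $\Gamma'$ has finitely many large cusps. The groups $\Gamma$ and $\Gamma'$ have the same parabolic fixed points, with the same ranks, and each $\Gamma$-orbit is a union of $\Gamma'$-orbits. This proves Theorem \ref{Main}.

\end{document}
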